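# Universality in extensive-rank matrix denoising

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe $Y=\sqrt\lambda\,XX^\top/N+Z$, where $X$ is an $N\times M$ matrix with i.i.d. entries, $M/N\to\alpha>0$, and $Z$ is GOE noise. For Gaussian $X$, the best estimator of $XX^\top$ shrinks the eigenvalues of $Y$. We prove Semerjian's conjecture that, for every prior, eigenvalue shrinkage remains optimal among polynomial estimators of any fixed degree. For symmetric sub-Gaussian priors we extend this to degree $cN$. For bounded priors we show that it is optimal among all estimators whenever $\lambda$ is below the rank-one reconstruction threshold. This establishes the denoising phase conjectured by Barbier, Camilli, Ko and Okajima. No larger threshold works for every $\alpha$.

## 1. Introduction

### The problem

Let $P$ be a law on $\mathbb R$ with mean 0, variance 1 and all moments finite. Let $X\in\mathbb R^{N\times M}$ have i.i.d. entries of law $P$ and columns $x^1,\dots,x^M$, with $M/N\to\alpha\in(0,\infty)$. For fixed $\lambda>0$ put
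$$S=XX^\top/N,\qquad Y=\sqrt\lambda\,S+Z,$$
where $Z$ is an independent GOE matrix with $\operatorname{Var}Z_{ab}=(1+\delta_{ab})/N$. Define
$$\mathrm{mmse}_N^{\le D}=\min_f\ \frac1M\,\mathbb E\|S-f(Y)\|_F^2 ,$$
where the entries of $f$ are polynomials of degree at most $D$ in the entries of $Y$. For $D=\infty$ we allow all measurable $f$ and write $\mathrm{mmse}_N$.

The limiting spectral density $\rho$ of $Y$ does not depend on $P$. Set
$$g(w)=\int\frac{\rho(a)\,da}{w-a},\qquad \xi(a)=2\operatorname{Re}g(a+i0),\qquad \Phi=\int\xi^2\rho=\frac{4\pi^2}{3}\int\rho^3,$$
$$\mathrm{mmse}_*(\alpha,\lambda)=\frac{1-\Phi}{\alpha\lambda},\qquad \iota_*(\alpha,\lambda)=\frac14\int_0^\lambda \mathrm{mmse}_*(\alpha,t)\,dt .$$
The *rotationally invariant estimator* (RIE) is $(Y-\xi(Y))/\sqrt\lambda$ [LP, BABP]. Its error tends to $\mathrm{mmse}_*$ for every $P$. The question is whether knowing $P$ allows one to do better.

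### Previous results

For Gaussian $P$ the model is orthogonally invariant, the RIE is asymptotically Bayes-optimal, and $I(X;Y)/MN\to\iota_*$ [MKMZ, PBM]. For other priors, the mutual information is known at bounded rank [BDM, LM] and at rank $o(\sqrt{\log N})$ [BKR]. At rank one, the optimal low-degree error was determined in [MW, Li, FJSW].

At extensive rank there are two conjectures for non-Gaussian priors.

* Semerjian [Se] conjectured that for every fixed $D$, the optimal degree-$D$ estimator and its error are asymptotically independent of $P$. He treated $D\le3$.
* Barbier, Camilli, Ko and Okajima [BCKO] proved that the analogous statement for unrestricted estimators can fail at large $\lambda$. From simulations, they conjectured that it holds in a *denoising phase* at small $\lambda$. They also conjectured that beating the RIE outside this phase is algorithmically hard.

To our knowledge, the first conjecture was open for every $D\ge4$, and the limit of $\mathrm{mmse}_N$ was not known for any non-Gaussian $P$ at any $\alpha,\lambda>0$.

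### New results

Let $\xi_D$ be the projection of $\xi$ in $L^2(\rho)$ onto polynomials of degree at most $D$.

**Theorem 1 (Semerjian's conjecture).** For all $P,\alpha,\lambda$ and every fixed $D\ge1$,
$$\mathrm{mmse}_N^{\le D}\to\frac{1-\int\xi_D^2\,\rho}{\alpha\lambda}.$$
The estimator $(Y-\xi_D(Y))/\sqrt\lambda$ attains this limit.

**Theorem 2 (growing degree).** Let $P$ be sub-Gaussian. There is $c=c(P,\alpha)>0$ with the following property. Suppose $D_N\to\infty$, and that either $P$ is symmetric and $D_N\le cN$, or $D_N\le cN^{1/4}$. Then $\mathrm{mmse}_N^{\le D_N}\to\mathrm{mmse}_*(\alpha,\lambda)$ for every $\lambda>0$.

For independent $x\sim P$ and $n\sim\mathcal N(0,1)$, let $\psi(r)=r/2-I(x;\sqrt r\,x+n)$. Put
$$\phi(\lambda)=\sup_{r\ge0}\Big[\psi(r)-\frac{r^2}{4\lambda}\Big],\qquad \lambda_1=\sup\{\lambda:\phi(\lambda)=0\}.$$
This is the reconstruction threshold of the rank-one spiked Wigner model. For bounded $P$ it lies in $(0,1]$, and for uniform $\pm1$ entries it equals 1 [EKJ].

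**Theorem 3 (the denoising phase).** Let $P$ have bounded support.

(a) If $\lambda<\lambda_1$, then for every $\alpha>0$,
$$\mathrm{mmse}_N\to\mathrm{mmse}_*(\alpha,\lambda),\qquad I(X;Y)/MN\to\iota_*(\alpha,\lambda).$$

(b) If $\lambda>\lambda_1$, then $\limsup_N I(X;Y)/MN<\iota_*(\alpha,\lambda)$ for all sufficiently small $\alpha$.

For $\pm1$ entries, therefore, the RIE is Bayes-optimal when $\lambda<1$. At large $\lambda$ it is suboptimal [BCKO], yet no polynomial of degree $cN$ improves on it. We do not locate the transition at fixed $\alpha$.

### Method

Kunisky, Moore and Wein [KMW] analyse invariant polynomials through *distinct-index graph moments*; see also [We, JP]. These moments are exactly orthogonal and behave simply under independent sums. A low-degree bound thus becomes a weighted count of multigraphs.

Our $Y$ does not have an invariant law. It is, however, an invariant function of $X$ under $X\mapsto XO$ for $O\in O(M)$. We therefore use graph moments whose edges carry distinct *column* indices. They serve as dual certificates in the sense of [ScW, SoW].

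We apply them to the commutator $[S,Z]$. Section 2 shows that the RIE is optimal as soon as this commutator cannot be estimated. Section 3 proves Theorem 1 directly. Sections 4 and 5 verify the commutator criterion for Theorems 2 and 3.

**Notation.** For a random scalar or matrix, $\|A\|_2^2=\mathbb E\|A\|_F^2$. The operator norm is $\|\cdot\|$. Constants $c,C$ may change from line to line. We write $\Pi_D$ for the entrywise $L^2$ projection onto polynomials of degree at most $D$ in $Y$, and $\Pi_\infty=\mathbb E[\,\cdot\mid Y]$. For $D\ge1$,
$$\lambda M\cdot\mathrm{mmse}_N^{\le D}=\|Z-\Pi_DZ\|_2^2=N+1-\|\Pi_DZ\|_2^2. \tag{1}$$

## 2. A commutator criterion

We use three standard facts [MS, Bi].

* For every noncommutative polynomial $F$, we have $N^{-1}\mathbb E\operatorname{tr}F(S,Z)\to\tau(F(s,z))$. Here $s$ and $z$ are free, $z$ is standard semicircular, and all free cumulants of $s$ equal $\alpha$.
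* We have $\tau(zF)=(\tau\otimes\tau)(\partial_zF)$, where $\partial_z$ is the free difference quotient.
* The function $g$ extends continuously to the closed upper half-plane. Since $\rho$ has compact support, $|g(w)|\le C/(1+|w|)$.

Put $y=\sqrt\lambda s+z$ and $Q=(w-y)^{-1}$. Since $\partial_zQ=Q\otimes Q$, we get $\tau(zQ)=g(w)^2$. Stieltjes inversion gives $\tau(z\,p(y))=\int p\,\xi\rho$ for polynomials $p$. Hence
$$N^{-1}\|Z-p(Y)\|_2^2\to1-\Phi+\int(p-\xi)^2\rho. \tag{2}$$
Polynomials are dense in $L^2(\rho)$. So $\limsup\mathrm{mmse}_N^{\le D_N}\le\mathrm{mmse}_*$ whenever $D_N\to\infty$, and only lower bounds remain to be proved.

Let $\nu$ be the compactly supported probability measure on $\mathbb R^2$ given by
$$\int f(a)h(b)\,d\nu=\tau\big(zf(y)\,z\,h(y)\big).$$
It is the limit in moments of $N^{-1}\mathbb E\sum_{k,l}(v_k^\top Zv_l)^2\delta_{(y_k,y_l)}$, where $(y_k,v_k)$ are the eigenpairs of $Y$.

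**Lemma 4.** $\nu\{a=b\}=\Phi$.

*Proof.* Let $w=t+i\eta$ with $\eta>0$, and write $g=g(w)$. Integration by parts gives
$$\tau(zQzQ^*)=|g|^2+(g+\bar g)\,\tau(zQQ^*),\qquad \tau(zQQ^*)=(g+\bar g)\,\tau(QQ^*).$$
Also $\tau(QQ^*)=-\operatorname{Im}g/\eta$. By residues,
$$\frac\eta\pi\int\frac{dt}{(t+i\eta-a)(t-i\eta-b)}=\frac{2i\eta}{b-a+2i\eta}.$$
Integrating against $\nu$, we obtain
$$\int\frac{2i\eta}{b-a+2i\eta}\,d\nu=\frac1\pi\int\Big[\eta|g|^2-4(\operatorname{Re}g)^2\operatorname{Im}g\Big]dt .$$
Let $\eta\downarrow0$. By dominated convergence, the left side tends to $\nu\{a=b\}$ and the right side to $\int\xi^2\rho$. ∎

**Proposition 5.** Let $P$ be sub-Gaussian and $1\le D=D_N\le\infty$. Suppose that for each fixed $L$ and all large $N$ there is a random matrix $\Delta$ with
$$\Pi_{D+L}\Delta=\Pi_{D+L}[S,Z],\qquad \|\Delta\|_2^2=O(N^{1/2}),\qquad \mathbb E\|\Delta\|_F^4\le N^{O(N)}.$$
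Then $\liminf\mathrm{mmse}_N^{\le D}\ge\mathrm{mmse}_*$.

*Proof.* Let $q(t)=1-t\,p(t)$, where $p$ is a real polynomial of degree $L$. Write $\mathrm{ad}\,A=[Y,A]$. Then
$$Z=q(\mathrm{ad})Z+\sqrt\lambda\,p(\mathrm{ad})[S,Z].$$
The map $\mathrm{ad}$ is self-adjoint for the Frobenius inner product and raises degrees in $Y$ by at most one. Therefore $\Pi_D\,p(\mathrm{ad})([S,Z]-\Delta)=0$, and
$$\|\Pi_DZ\|_2\le\|q(\mathrm{ad})Z\|_2+C\,\big\|(1+\|Y\|)^L\Delta\big\|_2 .$$

Choose $\epsilon>0$ with $2L\epsilon<1/2$. The event $\|Y\|\le N^\epsilon$ contributes $o(N)$ to the square of the last term. Its complement contributes $o(1)$, by Cauchy–Schwarz and the bound $\mathbb P(\|Y\|>t)\le Ce^{-cNt}$ for $t\ge C$ [Ve]. Thus
$$\limsup N^{-1}\|\Pi_DZ\|_2^2\le\int q(a-b)^2\,d\nu .$$
By Weierstrass approximation, the infimum of the right side over $q$ with $q(0)=1$ is $\nu\{a=b\}$. Now apply Lemma 4 and (1). ∎

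## 3. Fixed degree: proof of Theorem 1

A multigraph $G$, with loops allowed, is a vector $(G_e)$ of edge multiplicities. Put $|G|=\sum G_e$, $G!=\prod G_e!$ and $t^G=\prod t_e^{G_e}$. Let $V(G)$ be the set of endpoints of its edges.

The *transform* of a square-integrable random variable $U$ is the formal power series
$$\widehat U(t)=\frac{\mathbb E\,[U\exp\sum_et_eY_e]}{\mathbb E\exp\sum_et_eY_e}=\sum_G\kappa(U,Y_G)\frac{t^G}{G!}.$$
Here $e$ ranges over pairs $a\le b$, and $\kappa(U,Y_G)$ is the joint cumulant of $U$ and the entries of $Y$ listed by $G$. Multiplying by the denominator shows that
$$\widehat U=\widehat{U'}\ \text{ up to degree }D\quad\Longrightarrow\quad\Pi_DU=\Pi_DU'. \tag{3}$$

The monic Hermite polynomials in the entries of $Z$ are orthogonal. The one indexed by $G$ has transform $\prod_e(t_e\operatorname{Var}Z_e)^{G_e}$ and squared norm $G!\prod_e(\operatorname{Var}Z_e)^{G_e}$. Taking $U'$ to be a combination of them gives the bound of Schramm and Wein [ScW]:
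$$\|\Pi_DU\|_2^2\le\sum_{|G|\le D}N^{|G|}\,\kappa(U,Y_G)^2. \tag{4}$$

**Lemma 6.** There are linear functionals $a_1,a_2,\dots$ on the span of the symbols $Z,I,Y,Y^2,\dots$ such that, for fixed $F$ in this span, fixed $D$ and $i\ne j$,
$$N\|\Pi_DF_{ij}\|_2^2\le\sum_{\ell=1}^Da_\ell(F)^2+o(1),\qquad \operatorname{Var}F_{ii}=O(1/N).$$

*Proof.* A joint cumulant of $r$ entries of $Y$ and $Z$ is $O(N^{1-r})$, because cumulants add over the independent columns and the noise. It vanishes unless the $r$ edges form a connected multigraph of minimum degree at least 2, because the coordinates of a column are independent and centred. Call such an edge set a *block*. Loops count twice in degrees, and both loops and double edges count as cycles.

Every block contains a cycle. Counting dimensions in the cycle space over $\mathbb F_2$ gives:

(∗) If the edges of a connected multigraph are partitioned into $b$ blocks, then $b\le|E|-|V|+1$. If equality holds, every block is a cycle, and every subgraph with all degrees even is a union of blocks.

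Take $F=Y^n$, or $F=Z$ with $n=1$. Expand $F_{ij}$ over $n$-step walks from $i$ to $j$. Let $G$ have $k$ edges and $v$ vertices other than $i,j$. By the Leonov–Shiryaev formula for cumulants of products, $\kappa(F_{ij},Y_G)$ is a sum over walks and over partitions of the $n+k$ edges into blocks, each containing a step of the walk. The summand is the product of the cumulants of the blocks.

Suppose there are $b$ blocks, and the walk has $f$ vertices outside $V(G)\cup\{i,j\}$. The terms of this shape contribute $O(N^{\delta-k})$, where $\delta=b+f-n$. We bound $\delta$ in two ways.

First, delete the edges of $G$ and merge $V(G)\cup\{i,j\}$ into one vertex. The result is connected, with cycle space of dimension $n-f$. What remains of each block is nonempty and has at most one vertex of degree 1, so it contains a cycle. Hence $\delta\le0$.

Second, apply (∗) to the union of the walk and $G$, which is connected. This gives $\delta\le k-v-1$. Suppose equality holds. Then $G$ contains no cycle, since every block contains a step of the walk. The union has even degrees, so $G$ has odd degree exactly at $i$ and $j$. Thus $G$ is a simple path from $i$ to $j$.

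For any other $G$, adding the two bounds gives $2\delta\le k-v-2$. There are $O(N^v)$ graphs of its shape, so they contribute $O(N^{v-k+2\delta})=O(N^{-2})$ to (4).

For a path with $\ell$ edges, $\delta\le0$ and $M/N\to\alpha$ imply that $N^\ell\kappa(F_{ij},Y_G)$ converges. Call the limit $a_\ell(F)$. There are at most $N^{\ell-1}$ such paths. Setting $a_\ell(I)=0$ and using linearity of $\kappa$, we get the first claim from (4).

For the variance, expand over two closed $n$-step walks at $i$, with $f$ other vertices in total. Some block must meet both walks. The first walk has even degrees and is not a union of blocks, so (∗) is strict and $b\le2n-f-1$. Each shape contributes $O(N^{b+f-2n})=O(1/N)$. ∎

*Proof of Theorem 1.* Let $\mathcal V$ be the $D$-dimensional space of polynomials $p$ of degree at most $D$ with $\int p\rho=0$. For $p\in\mathcal V$, we have $\mathbb E\,p(Y)_{ii}\to0$. By Lemma 6, the diagonal of $p(Y)$ therefore has squared norm $o(N)$.

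If $a_\ell(p(Y))=0$ for all $\ell\le D$, then Lemma 6 and $\Pi_Dp(Y)=p(Y)$ give $\|p(Y)\|_2^2=o(N)$. This forces $\int p^2\rho=0$, so $p=0$. Hence $p\mapsto(a_\ell(p(Y)))_{\ell\le D}$ is a bijection from $\mathcal V$ to $\mathbb R^D$.

Choose $p\in\mathcal V$ with $a_\ell(Z-p(Y))=0$ for all $\ell\le D$. Lemma 6 gives $\|\Pi_DZ-p(Y)\|_2^2=o(N)$. So $p(Y)$ is an asymptotically optimal degree-$D$ estimator of $Z$, and (2) forces $p=\xi_D$. Equations (1) and (2) finish the proof. ∎

## 4. Growing degree: proof of Theorem 2

Fix $i\neq j$. Put $r=4$ if $P$ is symmetric and $r=3$ otherwise.

### 4.1 The transform of the commutator

Reparametrise $t$ by a symmetric matrix $\Theta$, through $\sum t_eY_e=\frac N{2\sqrt\lambda}\operatorname{tr}\Theta Y$. For $x$ with i.i.d. coordinates of law $P$, write
$$\langle F\rangle=\mathbb E[F(x)e^{H(x)}]\big/\mathbb E\,e^{H(x)},\qquad\text{initially with } H(x)=\tfrac12x^\top\Theta x .$$
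The exponential in the transform factors over the columns and the noise. This gives two rules.

* For distinct $\mu_1,\dots,\mu_k$, the transform of $\prod_lF_l(x^{\mu_l})$ is $\prod_l\langle F_l\rangle$.
* One further factor $\sqrt\lambda Z_{ab}$ multiplies this transform by $\Theta_{ab}$.

In particular,
$$\widehat{[S,Z]_{ij}}=\frac M{N\sqrt\lambda}\,\langle x_i\partial_jH-x_j\partial_iH\rangle. \tag{5}$$

We will expand (5) in the correlations of the tilted measure instead of its couplings. In physics this change of variables is the second Legendre transform [CJT, SM].

Let $\{i,j\}\subseteq V\subseteq[N]$. Call $H$ *admissible* if it is a polynomial of degree at most 2 in $(x_a)_{a\in V}$, and is even when $P$ is symmetric. Its coefficients may be formal power series without constant term.

Let $\gamma=\mathbb Ex_a^3$. Define *features* $T_e$ as follows. Each pair $a\ne b$ has the feature $x_ax_b$. Each vertex $a$ has up to two features, regarded as two kinds of loop:

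* $x_a$, if $P$ is not symmetric;
* $x_a^2-\gamma x_a-1$ divided by its $L^2$ norm, if that norm is nonzero.

The features are centred and orthonormal. In this section, multigraphs are multisets of features.

The last norm vanishes exactly when $P$ is supported on two points. In that case put $\sigma(x)=(2x-\gamma)/\sqrt{\gamma^2+4}$, so that $\sigma^2=1$ on the support. Otherwise put $\sigma=0$. Define
$$W(H)=\Big(\langle x_i\partial_jH\rangle-\langle x_i\sigma(x_j)\rangle\,\langle\sigma(x_j)\partial_jH\rangle\Big)-(i\leftrightarrow j). \tag{6}$$

Every admissible $H$ differs from some $H_\theta=\sum_e\theta_eT_e$ by a constant and, for two-point $P$, by multiples of the polynomials $x_a^2-\gamma x_a$. These differences leave $\langle\cdot\rangle$ unchanged. They change $\partial_aH$ by a multiple of $\sigma(x_a)$, which cancels in (6). So $W(H)=W(H_\theta)$.

The correlations $u_e=\langle T_e\rangle$ satisfy $u_e=\theta_e+O(\theta^2)$, so $\theta\mapsto u$ is formally invertible. Hence there is a unique power series $\Psi_V$ such that
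$$W(H)=\Psi_V(u)=\sum_Gc_G\,u^G\qquad\text{for all admissible }H .$$

**Lemma 7.** The coefficient $c_G$ is the same for all $V\supseteq V(G)\cup\{i,j\}$. If $c_G\ne0$, then $|G|\ge2$, both $i$ and $j$ lie in $V(G)$, and every other vertex of $G$ lies on at least $r$ edges.

*Proof.* The series $W(H_\theta)$ has no constant term, and its linear term is $\theta_{ij}-\theta_{ij}=0$.

Let $I_a$ be the ideal generated by $\{\theta_e:e\ni a\}$. When these variables vanish, $x_a$ is independent of the other coordinates and has law $P$, so $u_e=0$ for $e\ni a$. Thus $\theta\mapsto u$ preserves this coordinate subspace. It is invertible there, so its inverse preserves the subspace too. Therefore $I_a$ is also generated by $\{u_e:e\ni a\}$.

When $\theta_e=0$ for all $e\ni i$, every term of (6) vanishes. So $W\in I_i$, and likewise $W\in I_j$.

Now let $a\ne i,j$. Write $H_\theta=H_0+x_ah+\ell(x_a)$, where $h=\sum_{b\ne a}\theta_{ab}x_b$ and $H_0$ does not involve $x_a$. Integrating out $x_a$ gives
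$$\mathbb E_{x_a}e^{H_\theta}=e^{\widetilde H},\qquad \widetilde H=H_0+\text{const}+\sum_{n\ge1}\kappa_nh^n/n!,$$
where the $\kappa_n$ are the cumulants of $P$ tilted by $e^\ell$. For $F$ not involving $x_a$, the averages $\langle F\rangle$, $\langle F\partial_iH\rangle$ and $\langle F\partial_jH\rangle$ are unchanged when $H_\theta$ is replaced by $\widetilde H$. For the last two, differentiate the displayed identity.

Let $H'$ be $\widetilde H$ with the terms $n\ge3$ removed. If $P$ is symmetric, the odd $\kappa_n$ vanish. So in both cases $H'$ is admissible on $V\setminus a$, and $H'\equiv\widetilde H$ modulo $I_a^r$. Consequently
$$\Psi_V(u)\equiv W(H')=\Psi_{V\setminus a}(u(H'))\equiv\Psi_{V\setminus a}\big((u_e)_{e\not\ni a}\big)\pmod{I_a^r}.$$
This proves the remaining assertions. ∎

### 4.2 The size of the coefficients

In this subsection constants depend only on $P$. For a complex symmetric matrix $A$, write $|A|=(|A_{ab}|)$ and $\|A\|_*=\big\||A|\big\|$. The next lemma is proved by a cluster expansion in the style of [KP].

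**Lemma 8.** Let $P$ be symmetric, with $\mathbb Ex^{2n}\le K^nn!$ for all $n$, where $K\ge1$. Let $H=x^\top\Theta x/2$ with $\Theta$ complex and $\|\Theta\|_*\le1/(16K^2)$. Then $\mathbb Ee^H\ne0$ and $\|\langle xx^\top\rangle\|_*\le4K$.

*Proof.* For $A\subseteq V$, let $\mathcal Z_A$ be $\mathbb Ee^H$ with $\Theta$ restricted to $A$. Writing $d_v$ for degrees,
$$\mathcal Z_A=\sum_{G\text{ on }A}\frac{\Theta^G}{G!\,2^{\#\text{loops}}}\prod_v\mathbb Ex^{d_v}.$$
The sum converges absolutely, since $\mathbb E\exp(\|\Theta\|_*|x|^2/2)<\infty$. Only graphs with even degrees contribute.

Let $\mathcal G_{ab}$ be the set of connected multigraphs with an Euler trail from $a$ to $b$. When $a=b$, include the edgeless graph on the vertex $a$. For $G\in\mathcal G_{ab}$ with $k$ edges, the trail visits $v$ exactly $n_v=(d_v+\delta_{va}+\delta_{vb})/2$ times, and $\sum n_v=k+1$. Put
$$\beta(G)=\frac{|\Theta|^G}{G!}\prod_{v\in V(G)}2K^{n_v}n_v! .$$

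Orient $G$ along one Euler trail and add an edge from $b$ to $a$. The result is an Eulerian digraph with out-degrees $n_v$. By the BEST theorem it has at least $\prod(n_v-1)!$ Euler circuits. Each vertex sequence arises from at most $G!$ of them. So at least $\prod(n_v-1)!/G!$ walks from $a$ to $b$ have edge multiset $G$. Since $2n\le2^n$ for $n\ge1$,
$$\sum_{G\in\mathcal G_{ab},\,|G|=k}\beta(G)\le(2K)^{k+1}(|\Theta|^k)_{ab}. \tag{7}$$

We show by induction on $|A|$ that $\mathcal Z_A\ne0$ and $|\mathcal Z_{A\setminus a}|\le2|\mathcal Z_A|$ for $a\in A$. In the sum for $\mathcal Z_A$, split off the component $G$ containing $a$. The rest sums to $\mathcal Z_{A\setminus V(G)}$. The induction hypothesis and (7) give
$$\Big|\frac{\mathcal Z_A}{\mathcal Z_{A\setminus a}}-1\Big|\le\sum_{G\in\mathcal G_{aa},\,|G|\ge1}\beta(G)\le\sum_{k\ge1}\frac{(2K)^{k+1}}{(16K^2)^{k}}\le\frac12 ,$$
which completes the induction.

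In the same expansion of $\mathbb E[x_ax_be^H]$, parity forces the component of $a$ to lie in $\mathcal G_{ab}$. Hence
$$|\langle x_ax_b\rangle|\le\sum_{G\in\mathcal G_{ab}}\beta(G)\le\sum_{k\ge0}(2K)^{k+1}(|\Theta|^k)_{ab}.$$
The matrix on the right has operator norm at most $4K$. ∎

**Lemma 9.** Let $P$ be sub-Gaussian. For every $V$ and $k\ge2$,
$$\sum_{G:\ |G|=k,\ V(G)=V}c_G^2\,G!\ \le\ \begin{cases}(Ck)^k&\text{if $P$ is symmetric,}\\ (Ck)^{2k}&\text{in general.}\end{cases}$$

*Proof.* Suppose that, in some norm on complex vectors $(\theta_e)$, the maps $u$ and $W$ are holomorphic and bounded by $C$ on a ball of radius $c$. We have $u(0)=0$ and $Du(0)=\mathrm{Id}$. Cauchy's estimates give $\|Du-\mathrm{Id}\|\le1/2$ on a smaller ball. By the contraction principle, $u$ has a holomorphic inverse on a ball whose radius depends only on $c$ and $C$. So $\Psi_V$ is bounded on that ball. If the ball contains the polydisc with radii $\varepsilon_e$, then
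$$|c_G|\le C\prod_{e:\,G_e>0}\varepsilon_e^{-G_e}. \tag{8}$$
We apply this with two different norms.

*Symmetric $P$.* Regard $\theta$ and $u$ as symmetric matrices, with the norm $\|\cdot\|_*$. Then $H_\theta=x^\top\Theta x/2+\text{const}$, with $\|\Theta\|_*\le C\|\theta\|_*$. Lemma 8 bounds $u$. It also bounds $W$, which is built from entries of $\langle xx^\top\rangle$ and $\langle xx^\top\rangle\Theta$.

Take $\varepsilon_{ab}=c\,G_{ab}/\sqrt{d_ad_b}$. The Schur test with the vector $(\sqrt{d_a})$ gives $\|\varepsilon\|_*\le c$. By (8) and $d!\le d^d\le e^dd!$,
$$c_G^2\,G!\le C^k\,\frac{\prod_ad_a!}{G!}.$$
The number of pairings of half-edges that realise $G$ is $\prod_a d_a!/(G!\,2^{\#\text{loops}})$. For a fixed degree sequence, these numbers sum to $(2k-1)!!\le k^k$. There are at most $4^k$ degree sequences on $V$. This gives the first bound.

*General $P$.* Use the Euclidean norm $|\theta|$. By the Hanson–Wright and Hoeffding inequalities [Ve], $H_\theta$ has sub-exponential norm at most $C|\theta|$. So $\|e^{H_\theta}-1\|_2\le1/2$ on a ball of radius $c$. On that ball $|\langle F\rangle|\le3\|F\|_2$ for all $F$, which bounds $W$. Bessel's inequality gives $|u|\le3$.

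Taking $\varepsilon_e=c\sqrt{G_e/k}$ in (8) gives $c_G^2\,G!\le(Ck)^k$. Since $|V|\le2k$, there are $O(k^2)$ features and hence at most $(Ck)^k$ graphs $G$. ∎

### 4.3 The certificate

For a multigraph $G$ with edges $e_1,\dots,e_k$, define the distinct-index graph moment
$$m^!_G(X)=\sum_{\mu_1,\dots,\mu_k\text{ distinct}}\ \prod_{l=1}^kT_{e_l}(x^{\mu_l}).$$
Write $M^{\underline k}=M(M-1)\cdots(M-k+1)$. Orthonormality of the centred features and the first rule of Section 4.1 give
$$\mathbb E[m^!_G\,m^!_{G'}]=\mathbf 1_{G=G'}\,G!\,M^{\underline k},\qquad \widehat{m^!_G}=M^{\underline k}\,u^G.$$

Let $D'=2cN$ if $P$ is symmetric and $D'=2cN^{1/4}$ otherwise, where $c=c(P,\alpha)$ is small. Set
$$U_{ij}=\sum_{|G|\le D'}c_G\,\frac{m^!_G(X)}{M^{\underline{|G|}}},\qquad\text{so that}\qquad \|U_{ij}\|_2^2=\sum_{|G|\le D'}\frac{c_G^2\,G!}{M^{\underline{|G|}}}.$$
Since $u$ has no constant term in $\Theta$, the transform of $U_{ij}$ agrees with $W(x^\top\Theta x/2)$ up to degree $D'$.

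By Lemma 7, a contributing graph with $k$ edges has $k\ge2$ and at most $v_k=\lfloor(2k-2)/r\rfloor$ vertices other than $i,j$. Note that
$$k-v_k\ge\max\{2,\ (1-2/r)k\}.$$
The number of possible vertex sets is at most $\sum_{v\le v_k}N^v/v!\le e^k(N/k)^{v_k}$. Also $M^{\underline k}\ge(M/2)^k$. By Lemma 9, the graphs with $k$ edges contribute at most
$$C^k(k/N)^{k-v_k}\quad\text{(symmetric case)},\qquad C^kk^k(k/N)^{k-v_k}\quad\text{(general case)}.$$

For $k\le6$ these bounds are $O(N^{-2})$. For $k>6$ they are at most $(Ck/N)^{k/2}$ and $(Ck^4/N)^{k/3}$ respectively. Choose $c$ so that the base is at most $1/2$ for all $k\le D'$. Each term is then $O(N^{-2}k^8\,2^{-k/3})$, and summing gives
$$\|U_{ij}\|_2=O(1/N). \tag{9}$$

It remains to restore the product terms subtracted in (6). The first of them is the transform of
$$B_{ij}=\frac{\sqrt\lambda}{M(M-1)}\sum_{\mu\ne\mu'}A_\mu A'_{\mu'},\qquad A_\mu=x_i^\mu\sigma(x_j^\mu),\quad A'_\mu=\sigma(x_j^\mu)(Zx^\mu)_j .$$
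The $A_\mu$ are i.i.d. and centred, so $\sum A_\mu$ has $L^4$ norm $O(\sqrt N)$.

Given $X$, the sum $\sum A'_\mu$ is a centred Gaussian with variance at most $\frac2N\sum_b\big(\sum_\mu\sigma(x_j^\mu)x_b^\mu\big)^2$. The inner sum has $L^4$ norm $O(\sqrt N)$ for $b\ne j$, and $O(N)$ for $b=j$. So $\sum A'_\mu$ also has $L^4$ norm $O(\sqrt N)$. Finally, $\|\sum_\mu A_\mu A'_\mu\|_2=O(N)$. Hence $\|B_{ij}\|_2=O(1/N)$.

The diagonal of $[S,Z]$ is zero. Define $\Delta_{ii}=0$ and
$$\Delta_{ij}=\frac M{N\sqrt\lambda}\,(U_{ij}+B_{ij}-B_{ji}).$$
By (3), (5) and (6), we have $\Pi_{D'}\Delta=\Pi_{D'}[S,Z]$. By (9) and the bound on $B_{ij}$, we have $\|\Delta\|_2^2=O(1)$.

Each $m^!_G/M^{\underline k}$ is an average of products of $k$ independent features, so its $L^4$ norm is at most $C^k$. There are $N^{O(k)}$ graphs with $k$ edges, and $|c_G|\le(Ck)^k$. Thus $\mathbb E\|\Delta\|_F^4\le N^{O(N)}$.

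Since $D_N+L\le D'$ for large $N$, Proposition 5 proves Theorem 2. ∎

## 5. All estimators: proof of Theorem 3

Let $P$ be bounded, and let $Y^\circ=\sqrt\lambda\,xx^\top/N+Z$ be the rank-one model, with $x\sim P^{\otimes N}$. We use two published results.

* **(R1)** $I(x;Y^\circ)/N\to\lambda/4-\phi(\lambda)$ [BDM, LM].
* **(R2)** Let $\lambda<\lambda_1$, and draw $x'$ from the posterior of $x$ given the off-diagonal entries of $Y^\circ$. Then $\mathbb E(x\cdot x'/N)^4=O(N^{-2})$ [EKJ, Theorem 10 of the arXiv version].

**Lemma 10.** Let $\lambda<\lambda_1$ and $i\ne j$, and put $\omega=x_i(Zx)_j-x_j(Zx)_i$. Then $\|\mathbb E[\omega\mid Y^\circ]\|_2^2=O(N^{-3/2})$.

*Proof.* We use a cavity argument. Put $v=(x_b)_{b\ne i,j}/\sqrt N$, and let $Y'$ be $Y^\circ$ with rows and columns $i,j$ deleted. Let $R=v\cdot v'$, where $v'$ is drawn from the posterior of $v$ given $Y'$.

*Step 1: $\mathbb E|R|^3=O(N^{-3/2})$.* For a posterior sample given any data,
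$$\mathbb E(x\cdot x')^4=\mathbb E\big|\mathbb E[x^{\otimes4}\mid\text{data}]\big|^2 .$$
This can only decrease when data or coordinates are discarded. So if $\tilde v,\hat v$ are posterior samples given only the off-diagonal part of $Y'$, then (R2) gives $\mathbb E(v\cdot\tilde v)^4=O(N^{-2})$.

The diagonal of $Y'$ reweights this posterior by
$$\ell(\tilde v)=\exp\sum_{b\ne i,j}\Big(\frac{\sqrt\lambda}2\,Y^\circ_{bb}\,\tilde x_b^2-\frac{\lambda\tilde x_b^4}{4N}\Big),\qquad \tilde x=\sqrt N\tilde v .$$
By Jensen's inequality, $\mathbb E|R|^3\le\mathbb E[\,|v\cdot\tilde v|^3\,\ell(\tilde v)/\ell(\hat v)]$. Given $v,\tilde v,\hat v$, the logarithm of this ratio is Gaussian with bounded mean and variance. Hölder's inequality completes the step.

*Step 2: a second-moment bound.* Condition on $Y'$. After shifting and rescaling, the remaining entries of $Y^\circ$ form a vector $f(x)+n$, with $n$ standard Gaussian. Moreover $\omega=h(x)\cdot n$. Explicitly,
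$$f=\sqrt\lambda\Big(x_iv,\ x_jv,\ \frac{x_ix_j}{\sqrt N},\ \frac{x_i^2-1}{\sqrt{2N}},\ \frac{x_j^2-1}{\sqrt{2N}}\Big),$$
$$h=\Big(-x_jv,\ x_iv,\ \frac{x_i^2-x_j^2}{\sqrt N},\ -\frac{\sqrt2\,x_ix_j}{\sqrt N},\ \frac{\sqrt2\,x_ix_j}{\sqrt N}\Big).$$

Let $\mathbb E_x$ denote expectation over $x$ given $Y'$. Under it, $x_i$, $x_j$ and $v$ are independent, and $x_i,x_j\sim P$. Put
$$L(o)=\mathbb E_x\,e^{f\cdot o-|f|^2/2},\qquad A(o)=\mathbb E_x\big[h\cdot(o-f)\,e^{f\cdot o-|f|^2/2}\big].$$
The observed vector has density $L$ with respect to the standard Gaussian measure $\Gamma$, and $\mathbb E[\omega\mid Y^\circ]=A/L$. Since $\mathbb E_xf=0$ and $|f|\le C$, Jensen's inequality gives $L\ge c$ everywhere. The conditional second moment of $A/L$ is therefore
$$\int\frac{A^2}{L}\,d\Gamma\le C\int A^2\,d\Gamma=C\,\mathbb E_{x,x'}\Big[e^{f\cdot f'}\big(h\cdot h'+(h\cdot f')(h'\cdot f)\big)\Big], \tag{10}$$
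where $x'$ is a conditionally independent copy of $x$.

*Step 3: cancellation.* Put
$$p=x_ix_i'+x_jx_j',\qquad d=x_ix_j'-x_jx_i',\qquad b=(x_i^2-x_j^2)(x_i'^2-x_j'^2)+4x_ix_jx_i'x_j' .$$
Then $h\cdot h'=pR+b/N$. Up to errors $O(1/N)$, we also have
$$f\cdot f'=\lambda pR,\qquad h\cdot f'=\sqrt\lambda\,dR,\qquad h'\cdot f=-\sqrt\lambda\,dR .$$
The bracket in (10) thus equals
$$pR+b/N+\lambda(p^2-d^2)R^2+O\big(|R|^3+|R|/N+N^{-2}\big).$$
The triple $(p,d,b)$ is independent of $R$, with $\mathbb Ep=\mathbb Eb=0$ and $\mathbb Ep^2=\mathbb Ed^2=2$. So only the error term survives, and Step 1 bounds its expectation by $O(N^{-3/2})$. ∎

*Proof of Theorem 3(a).* We have $[S,Z]_{ij}=N^{-1}\sum_\mu\omega_\mu$, where $\omega_\mu$ is $\omega$ evaluated at the column $x^\mu$. Revealing all the other columns can only increase the $L^2$ norm of the conditional expectation of $\omega_\mu$. It also reduces the model to $Y^\circ$. By Lemma 10 and the triangle inequality, $\Delta=\mathbb E[[S,Z]\mid Y]$ satisfies
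$$\|\Delta\|_2^2\le N^2(M/N)^2\cdot O(N^{-3/2})=O(N^{1/2}).$$
Its fourth moment is polynomial in $N$. Proposition 5 with $D=\infty$, together with (2), gives $\mathrm{mmse}_N\to\mathrm{mmse}_*$.

The I-MMSE identity [GSV] reads $\frac d{d\lambda}I(X;Y)/MN=\mathrm{mmse}_N/4$. Since $\mathrm{mmse}_N\le\|S\|_2^2/M=O(1)$, dominated convergence gives the limit of the mutual information. ∎

*Proof of Theorem 3(b).* By the chain rule and independence of the columns,
$$I(X;Y)\le\sum_\mu I\big(x^\mu;Y\mid(x^{\mu'})_{\mu'\ne\mu}\big)=M\,I(x;Y^\circ).$$
By (R1), for every $\alpha$,
$$\limsup_N I(X;Y)/MN\le\lambda/4-\phi(\lambda). \tag{11}$$

We next bound $\iota_*$ from below as $\alpha\to0$. Define $\nu_s$ like $\nu$, with $s$ in place of $z$. Since $[y,z]=-\sqrt\lambda\,[y,s]$, we have $\nu=\lambda\nu_s$ off the diagonal. Lemma 4 then gives $\mathrm{mmse}_*=\nu_s\{a\ne b\}/\alpha$.

Expand $\tau(sy^ksy^l)$ over noncrossing partitions. Each block of $s$'s has weight $\alpha$. To first order in $\alpha$, all the $s$'s therefore form one block, and the $z$'s are paired within the gaps between them. Hence $\tau(sy^ksy^l)/\alpha\to\chi_k\chi_l$, where
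$$\sum_{k\ge0}\chi_kw^{-k-1}=\frac{g_0(w)}{1-\sqrt\lambda\,g_0(w)}=\frac1{w-\sqrt\lambda-g_0(w)}$$
and $g_0$ is the Cauchy transform of the semicircle law. This is the Cauchy transform of a compactly supported probability measure $\chi$. Its only possible atom is at $\sqrt\lambda+1/\sqrt\lambda$, with mass $(1-1/\lambda)_+$.

So $\nu_s/\alpha\to\chi\otimes\chi$ weakly. The set $\{a\ne b\}$ is open, and therefore
$$\liminf_{\alpha\to0}\mathrm{mmse}_*(\alpha,\lambda)\ge1-(1-1/\lambda)_+^2 .$$
By Fatou's lemma,
$$\liminf_{\alpha\to0}\iota_*(\alpha,\lambda)\ge\frac\lambda4-\phi_0(\lambda),\qquad \phi_0(\lambda)=\frac14\int_0^\lambda(1-1/t)_+^2\,dt. \tag{12}$$

In view of (11) and (12), it remains to show that $\phi(\lambda)>\phi_0(\lambda)$. If $\lambda_1<\lambda\le1$, then $\phi(\lambda)>0=\phi_0(\lambda)$. If $\lambda>1$, put $r=\lambda-1$. The Gaussian is the unique unit-variance input that maximises mutual information in a scalar Gaussian channel. Since $P$ is not Gaussian,
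$$\phi(\lambda)\ge\psi(r)-\frac{r^2}{4\lambda}>\frac r2-\frac12\log(1+r)-\frac{r^2}{4\lambda}=\phi_0(\lambda).\qquad∎$$
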